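\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\al}{\alpha}\newcommand{\De}{\Delta}\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\tL}{\widetilde{\mathcal L}}\newcommand{\hM}{\widehat{\mathcal M}}
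\newcommand{\bn}{\boldsymbol n}\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\be}{\boldsymbol e}\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\ms}{\mathsf}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{\bf Peierls instability away from half filling\\ for the weakly coupled Holstein chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the static Holstein model, a chain of free fermions coupled to classical oscillators, and study its ground states at weak coupling. According to Peierls and Fr\"ohlich, at electron density $\rho$ the chain is modulated with wave number $2\pi\rho$ and a gap opens at the Fermi level. As a statement about the absolute minimum of the energy, this was known only for $\rho=1/2$. We prove it for every other rational density and for every Diophantine density. If $\rho$ is Diophantine, the ground state is unique and quasi-periodic, with an analytic hull function: it is Fr\"ohlich's sliding charge density wave. If $\rho=P/Q$, every ground state consists of configurations of period $Q$, and no non-degeneracy of the pinning energy is needed. No ansatz is made on the competing configurations. We also obtain the exact asymptotics of the amplitude of the modulation.
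\end{abstract}

\section{Introduction}\label{sec:1}

Peierls' theory explains why a one-dimensional metal becomes an insulator when its lattice is free to move \cite{P,F}. The simplest lattice setting for the question is the static, or adiabatic, Holstein model \cite{H}. A real variable $\phi_x$ is attached to each site $x$ of a chain, and spinless electrons move under the operator
\begin{equation}\label{eq:H}
(H_\phi\psi)_x=-\psi_{x+1}-\psi_{x-1}+\phi_x\psi_x .
\end{equation}
Let $E_1(\phi)<\dots<E_N(\phi)$ be the eigenvalues of $H_\phi$ on $\{1,\dots,N\}$ with Dirichlet conditions. The energy of the chain with $n$ electrons is
\begin{equation}\label{eq:EN}
\mathcal E_{N,n}(\phi)=\frac1{2g}\sum_{x=1}^N\phi_x^2+\sum_{j=1}^nE_j(\phi),
\end{equation}
where $g>0$ is the \emph{coupling constant}. One wants to describe the minimisers as $N\to\infty$ and $n/N$ tends to a \emph{density} $\rho\in(0,1)$.

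A modulation $2\De\cos(2\pi\rho x)$ opens a gap at the Fermi level. It gains an energy of order $\De^2\log(1/\De)$ per site at an elastic cost $\De^2/g$. So the uniform chain is not a minimiser, but the argument does not say which configurations are. The Peierls--Fr\"ohlich prediction is that they have the form $\phi_x=\bar\phi(\vt+2\pi\rho x)$, with a $2\pi$-periodic \emph{hull function} $\bar\phi$ which, at weak coupling, is smooth and close to a cosine.

At half filling the problem is well understood. Kennedy and Lieb \cite{KL} prove dimerisation for the related model in which the lattice modulates the hopping; see also \cite{LN,GKS}. Lebowitz and Macris \cite{LM} prove that the ground states of the Holstein model have period two. These proofs rest on the particle-hole symmetry, which does not preserve any other density. At general density exact solutions are known for special models, whose energy is built from conserved quantities of the Korteweg--de Vries or Toda equations \cite{Be,BDK}. The Holstein model is not of this type.

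For irrational $\rho$, Le Daeron and Aubry \cite{LA} find numerically that the hull function is analytic at weak coupling and discontinuous at strong coupling; see \cite{CQ} for recent computations on related models. The strong coupling regime is studied rigorously in \cite{AAR}. At weak coupling the closest result to ours is that of Benfatto, Gentile and Mastropietro \cite{BGM}. For $\rho=P/Q$ and a coupling which is small in terms of $Q$, they construct stationary points of period $Q$, which are local minima within a class of periodic fields. Mastropietro \cite{Ma1} obtains local minima for interacting electrons, and singles out irrational density as one of the main open problems. In \cite{Ma2} he treats irrational density for repulsive electrons, with the energy truncated at second order. As far as we know, two questions have remained open for \eqref{eq:EN} at weak coupling. The first is whether a smooth incommensurate stationary point exists; this is a problem of \emph{small divisors}. The second is what the absolute minimum is at any density other than $1/2$.

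In this paper we answer both, for all rational and all Diophantine densities. The strategy comes from the work of Corsi and Gentile on resonant motions in degenerate forced systems \cite{CG2}; see also \cite{CG1} and Cheng's earlier paper \cite{Ch}. In \cite{CG2} the equations are first modified so that the renormalised small divisors are automatically under control. An identity then relates the self-energy at zero momentum to the derivative of the bifurcation function. Finally, in the Hamiltonian case, the free phase is placed at an extremum of a primitive of that function, where the modification turns out to be inactive. No non-degeneracy is required.

We follow the same three steps. Our modification is a counterterm in the elastic energy, in the spirit of \cite{Mo}. Instead of resumming a series we use a Newton scheme, based on a long-range version of the factorisation in \cite{LeM}. The main new ingredient is a global inequality: \emph{every} even hull function close to the right cosine is an exact ground state of its own modified model. Its infinitesimal form controls the small divisors, while the inequality itself excludes all competing configurations. We do not determine the ground states at Liouville densities, for which we only have the approximate statement in Remark \ref{rmk:all}.

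Section \ref{sec:2} contains the statements. In Section \ref{sec:3} we study the electrons in a potential close to a cosine, and in Section \ref{sec:4} we prove the global inequality. Section \ref{sec:5} deals with the small divisors. In Section \ref{sec:6} we fix the phase and conclude. Two computations are left to the appendices.

\section{Results}\label{sec:2}

At a minimum of \eqref{eq:EN}, $-\phi_x/g$ is the electron density at $x$, so that $\phi_x\in[-g,0]$. We use the variables $V_x=\phi_x+g\rho\in[-g,g]$. A \emph{state} is a shift-invariant probability measure $\PP$ on $[-g,g]^\Z$, and $\langle\cdot\rangle$ denotes its expectation. Up to the constant $-g\rho^2/2$, the energy per site is
\begin{equation}\label{eq:e}
e(\PP)=\sup_{\mu\in\R}e_\mu(\PP),\qquad
e_\mu(\PP)=\Big\langle\frac{V_0^2}{2g}-\rho V_0+\rho\mu+\min\{H_V-\mu,0\}(0,0)\Big\rangle .
\end{equation}
Here $H_V$ acts on $\ell^2(\Z)$ and $A(x,y)$ denotes a matrix element of $A$. The function $\mu\mapsto e_\mu$ is concave, and it is maximal where the integrated density of states equals $\rho$. A \emph{ground state} is a minimiser of $e$.

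The substitution $\psi_x\to(-1)^x\psi_x$, $V\to-V$ exchanges $\rho$ and $1-\rho$. We therefore fix a compact interval $I\subset(0,1/2)$ and a number $\tau>1$, and take $\rho\in I$. Set $\T=\R/2\pi\Z$ and
\begin{equation}\label{eq:par}
\begin{gathered}
p=\pi\rho,\qquad \al=2p,\qquad \mu_0=-2\cos p,\qquad a=2\sin p,\\
\De=4a\tan p\;{\rm e}^{-2\pi a/g},\qquad v_0(\theta)=2\De\cos\theta .
\end{gathered}
\end{equation}
The letters $C,c$ denote positive constants which depend only on $I$ and $\tau$. The same holds for the constants in $O(\cdot)$ and for the threshold meant by ``$g$ small enough''. Since $c/g\le\log(1/\De)\le C/g$, any positive power of $\De$ is smaller than any power of $g$; we use this without comment.

\begin{hyp}\label{hyp1}
One has $\operatorname{dist}(n\rho,\Z)\ge\De\,n^{-\tau}$ for all $n\ge1$ such that $n\rho\notin\Z$.
\end{hyp}

Any given rational number, and any given Diophantine number of exponent $\tau$, satisfies Hypothesis \ref{hyp1} for all small $g$. For fixed $g$ the hypothesis holds for all $P/Q$ with $Q\le1/\De$, and it fails only on a subset of $I$ of measure $O({\rm e}^{-c/g})$.

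Given $v:\T\to\R$, write $V^\vt_x=v(\vt+x\al)$, and let $\PP_v$ be the law of $V^\vt$ when $\vt$ is uniformly distributed.

\begin{theorem}\label{thm:1}
Let $g$ be small enough and let $\rho\in I$ be irrational and satisfy Hypothesis \ref{hyp1}. Then there is an even real analytic function $v$, with $|v(\theta)-2\De\cos\theta|\le\De^{5/4}$, such that $\PP_v$ is the only ground state.
\end{theorem}

This is a case of a result which includes rational densities. Let $\PP_{v,\vt}$ be the unique state supported on the closure of the set of translates of $V^\vt$; for irrational $\rho$ it is $\PP_v$. With $L=\lfloor1/\De\rfloor$, we measure the distance of a state from the family $V^\vt$ by
\begin{equation}\label{eq:d}
d_v(\PP)=\Big\langle\min_{\vt\in\T}\frac1{2L}\sum_{x=0}^{2L-1}(V_x-V_x^\vt)^2\Big\rangle .
\end{equation}

\begin{theorem}\label{thm:2}
Let $g$ be small enough and let $\rho\in I$ satisfy Hypothesis \ref{hyp1}. Then there are an even real analytic function $v$, with $|v(\theta)-2\De\cos\theta|\le\De^{5/4}$, and a non-empty set $\Theta\subset\T$ with the following properties.

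(i) The ground states are exactly the mixtures of the states $\PP_{v,\vt}$, $\vt\in\Theta$. If $\rho$ is irrational then $\Theta=\T$. If $\rho=P/Q$ in lowest terms, then each $V^\vt$ has minimal period $Q$, and $\Theta$ is either finite or equal to $\T$.

(ii) For all $\vt$ the operator $H_{V^\vt}$ has no spectrum in $[\mu_0-c\De,\mu_0+c\De]$, and its integrated density of states equals $\rho$ on this interval.

(iii) Every state satisfies $e(\PP)\ge\min e+c\,d_v(\PP)$.
\end{theorem}

The proof goes as follows. Let $\varrho(v)(\theta)$ be the $(0,0)$ element of the spectral projection of $H_{V^\theta}$ on $(-\infty,\mu_0)$, and set
\begin{equation}\label{eq:F}
\cF(v)=v/g+\varrho(v)-\rho .
\end{equation}
The configuration $V^\vt$ is stationary if $\cF(v)$ vanishes on $\vt+\al\Z$. Define $Tw=w(\cdot+\al)$, and call $w$ \emph{invariant} if $Tw=w$. We split the stationarity condition into a \emph{range equation} and a \emph{bifurcation equation},
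\begin{subequations}
\begin{align}
&\cF(v)=\la(\theta)\sin\theta,\qquad\la\text{ odd and invariant},\label{eq:range}\\
&\la(\vt)=0 .\label{eq:bif}
\end{align}
\end{subequations}
For irrational $\rho$ the only continuous odd invariant function is $\la=0$. For even $v$ close to $v_0$ one can write $\cF(v)=U'\circ v$, and we show that $\PP_v$ minimises the \emph{modified energy}
\[
e^U_\mu(\PP)=e_\mu(\PP)-\langle U(V_0)\rangle
\]
for a suitable $\mu$. This allows us to solve \eqref{eq:range}. We then take $\vt$ at a minimum of the average of $U\circ v$ over $\vt+\al\Z$. Such a choice solves \eqref{eq:bif} and lets us remove $U$.

For the original problem the consequence is the following.

\begin{theorem}\label{thm:3}
Under the assumptions of Theorem \ref{thm:2}, let $n_N/N\to\rho$ and let $\phi^{(N)}$ minimise $\mathcal E_{N,n_N}$ over $\R^N$. Extend $\phi^{(N)}+g\rho$ periodically and let $\PP_N$ be the uniform measure on its translates. Then every weak limit point of $\PP_N$ is one of the ground states in Theorem \ref{thm:2}. In particular $\PP_N\to\PP_v$ if $\rho$ is irrational.
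\end{theorem}

\section{Transfer matrices}\label{sec:3}

From now on $g$ is small enough. Hypothesis \ref{hyp1} is not used before Section \ref{sec:5}; until then we only need ${\rm e}^{i\al}$ and ${\rm e}^{2i\al}$ to be bounded away from $1$. Let $\cH_s$ be the algebra of bounded $2\pi$-periodic holomorphic functions on $|\im\theta|<s$, with the sup norm $\|\cdot\|_s$. A bar over a function on $\T$ denotes its mean.

Write $z=\mu+i\eta$ and $\zeta=z-\mu_0$, and let $\bs=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. If $H_V\psi=z\psi$, then $\Psi_x=(\psi_x,\psi_{x-1})$ satisfies $\Psi_{x+1}=\ms A(V_x)\Psi_x$. Here and below
\[
\ms A(t)=\begin{pmatrix}t-z&-1\\1&0\end{pmatrix},\qquad
\ms C(\theta)=\begin{pmatrix}{\rm e}^{i\theta/2}&{\rm e}^{-i\theta/2}\\ {\rm e}^{i\theta/2-ip}&{\rm e}^{-i\theta/2+ip}\end{pmatrix}.
\]
One has $\det\ms C=ia$ and $\ms C(\theta+2\pi)=-\ms C(\theta)$; the sign will be immaterial. A direct computation gives
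\begin{equation}\label{eq:conj}
\ms C(\theta+\al)^{-1}\ms A(t)\,\ms C(\theta)=1+\frac{t-\zeta}a\,\ms N(\theta),\qquad
\ms N(\theta)=\be(\theta)\cdot\bs-i\sigma_3,
\end{equation}
where $\be(\theta)=(-\sin\theta,\cos\theta,0)$. Note that $\ms N^2=0$. Set $\ms M=1+(v-\zeta)\ms N/a$ and
\[
\begin{gathered}
E=\sqrt{\De^2+\eta^2},\qquad \bn^*=\frac{(0,\De,-\eta)}E,\qquad
\Sigma=\bn^*\cdot\bs,\qquad \ms P_\pm=\frac{1\pm\Sigma}2,\\
\ms K=\De\sigma_2+i\zeta\sigma_3,\qquad E_\zeta=\sqrt{\De^2-\zeta^2},\qquad \re E_\zeta>0 .
\end{gathered}
\]

\begin{lemma}\label{lem:frame}
Let $\mathfrak X$ be either $C^2(\T)$ or $\cH_s$ with $0<s\le1$. There is a constant $\eta_0>0$ such that the following holds. Let $v\in\mathfrak X$, $|\eta|\le\eta_0$ and $\|v-v_0\|+|\mu-\mu_0|\le\eta_0\De$, and set
\[
\ep'=E+\|v-v_0\|/E,\qquad \ep=\ep'+|\mu-\mu_0|/E .
\]
Then there are a matrix $\ms B$ and functions $\La_\pm$ over $\mathfrak X$, continuous in $(v,z)$, such that
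\[
\ms M(\theta)\ms B(\theta)=\ms B(\theta+\al)\ms D(\theta),\qquad \ms D=\La_+\ms P_++\La_-\ms P_- .
\]
In the norm of $\mathfrak X$ one has $\La_\pm=1\pm E/a+O(\ep E)$ and $\ms B=\ms R+O(\ep')$, where $\ms R=1+O(\ep)$ is independent of $\theta$ and $\ms R\Sigma\ms R^{-1}=\ms K/E_\zeta$.
\end{lemma}

\begin{proof}
We use a submultiplicative norm on $C^2(\T)$, and begin with an averaging step as in \cite{MP}. The function $(v_0-\zeta)\ms N$ has mean $\ms K$. Its other harmonics are $\pm1,\pm2$ and have size $O(E)$. So there is a trigonometric polynomial $\ms Y=O(E)$ with $a(T\ms Y-\ms Y)=(v_0-\zeta)\ms N-\ms K$, and
\[
(1+T\ms Y)^{-1}\ms M(1+\ms Y)=1+\ms K/a+O(\ep'E).
\]
One has $E_\zeta=E+O(|\mu-\mu_0|)$, and $\ms K/E_\zeta=\Sigma+O(\ep)$ is an involution. Hence $\ms R=(1+\ms K\Sigma/E_\zeta)/2$ has the stated properties. Conjugating by $\ms R$ we obtain $1+E_\zeta\Sigma/a+O(\ep'E)$. Let $m_{jk}$ be the entries of this matrix in an orthonormal eigenbasis of $\Sigma$. It is diagonalised by $\bigl(\begin{smallmatrix}1&y_2\\y_1&1\end{smallmatrix}\bigr)$ provided
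\[
y_1=T^{-1}\frac{m_{21}+m_{22}y_1}{m_{11}+m_{12}y_1},\qquad
y_2=\frac{m_{22}Ty_2-m_{12}}{m_{11}-m_{21}Ty_2}.
\]
For $\eta_0$ small, both right-hand sides are Lipschitz with constant $1-cE$ on the unit ball of $\mathfrak X$, and they are $O(\ep'E)$ at the origin. So they have fixed points $y_1,y_2=O(\ep')$. Then $\La_+=m_{11}+m_{12}y_1$ and $\La_-=m_{22}+m_{21}y_2$.
\end{proof}

We write $\ms F=\ms C\ms B$, $G=(H_{V^\theta}-z)^{-1}$ and $G_0=(H_0-z)^{-1}$.

\begin{defi}
A real function $v$ is \emph{admissible} if $\|v-v_0\|_{C^2}\le\De^{6/5}$.
\end{defi}

\begin{lemma}\label{lem:green}
Under the assumptions of Lemma \ref{lem:frame} one has
\begin{equation}\label{eq:G}
|G(x,y)|\le C{\rm e}^{-cE|x-y|},\qquad G(0,0)=\frac{\De\cos\theta+i\eta}{aE}+O(\ep).
\end{equation}
Moreover, statement (ii) of Theorem \ref{thm:2} holds for every admissible $v$.
\end{lemma}

\begin{proof}
The ranges of $\ms F\ms P_+$ and $\ms F\ms P_-$ give solutions $\psi^-$ and $\psi^+$ which decay at rate at least $cE$ towards $-\infty$ and $+\infty$, respectively. For $x\le y$ one has $G(x,y)=G(y,x)=\psi^-_x\psi^+_y/\det(\Psi^-_x,\Psi^+_x)$, which gives the first bound. The same formula reads $G(0,0)=a^{-1}\tr(\ms B\ms P_+\ms B^{-1}\ms N)$, which gives the second.

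Let $v$ be admissible and $z=\mu_0$. Then $\|G\|\le C/\De$, and the gap follows. We can take $\psi^-$ real, so that $\Psi^-_x=\ms C(\vt+x\al)(b_x,b_x^*)$ with $b_x\ne0$. The vector $(b_x,b_x^*)$ lies in the range of $\ms B\ms P_+$, so $b_x/b_x^*$ stays close to a fixed number. Also $b_{x+1}/b_x=1+O(\De)$ by \eqref{eq:conj}. Hence $\arg b_x$ stays close to a constant, and the sign changes of $\psi^-_x=2|b_x|\cos(px+\vt/2+\arg b_x)$ have density $p/\pi=\rho$. By Sturm's oscillation theorem \cite{T} this is the integrated density of states.
\end{proof}

For $\kappa>0$ define the truncated susceptibility of the free chain,
\[
\chi_\kappa(q)=-\frac1\pi\int_\kappa^\infty\sum_{x\in\Z}{\rm e}^{iqx}\re\big[G_0(0,x)^2\big]_{z=\mu_0+i\eta}\,d\eta .
\]
The next lemma is proved in Appendix \ref{app:a}.

\begin{lemma}\label{lem:chi}
For $\kappa$ small enough one has
\[
\chi_\kappa(\al)=\frac1{2\pi a}\log\frac{2a\tan p}\kappa+O(\kappa),\qquad
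\max_q\chi_\kappa(q)\le\chi_\kappa(\al)+C\kappa^{1/4}.
\]
\end{lemma}

With the choice of $\De$ in \eqref{eq:par}, this gives the \emph{gap equation}
\begin{equation}\label{eq:gap}
\frac1g=\chi_\kappa(\al)+\frac1{2\pi a}\int_0^\kappa\frac{d\eta}E+O\Big(\kappa+\frac{\De^2}{\kappa^2}\Big),\qquad\kappa\ge\De,
\end{equation}
because the integral is $\arsinh(\kappa/\De)=\log(2\kappa/\De)+O(\De^2/\kappa^2)$.

For an operator $A=\sum_xA_x(\theta)T^x$ set $[A]_s=\sum_x\|A_x\|_s(1+\De|x|)^2$. We denote by $A^t$ its transpose with respect to the bilinear form $(w,w')=\overline{ww'}$.

\begin{lemma}\label{lem:F}
Let $0<s\le1$. The map $\cF$ extends holomorphically to the ball $\|v-v_0\|_s<\eta_0\De$, with values in $\cH_s$. Its derivative $\cL(v)=g^{-1}+\sum_xK_xT^x$ is symmetric, and on the ball of half the radius
\begin{equation}\label{eq:Lb}
[\cL(v)]_s\le\frac Cg,\qquad[\cL(v)-\cL(\tilde v)]_s\le\frac C{g\De}\|v-\tilde v\|_s .
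\end{equation}
Moreover $\cF$ commutes with the reflection $\theta\to-\theta$, one has $\|\cF(v_0)\|_1\le C\De^{4/3}$, and
\begin{equation}\label{eq:ward}
\cL(v)\,v'=\cF(v)' .
\end{equation}
\end{lemma}

\begin{proof}
The extension is given by
\[
\varrho(v)=\frac12-\frac1{2\pi}\int_0^\infty\big[G(0,0)|_{z=\mu_0+i\eta}+G(0,0)|_{z=\mu_0-i\eta}\big]d\eta ,
\]
and $K_x=(2\pi)^{-1}\int_\R G(0,x)^2d\eta$. For $|\eta|\le\eta_0$ we use \eqref{eq:G}. For $|\eta|\ge\eta_0$ we use the Combes--Thomas bound $|G(x,y)|\le C|\eta|^{-1}{\rm e}^{-c|x-y|}$ \cite{CT}; the integrand of $\varrho$ is $O(\eta^{-2})$ there. Thus $\|K_x\|_s\le C(1+|x|)^{-1}{\rm e}^{-c\De|x|}$. This gives the first bound in \eqref{eq:Lb}, and Cauchy's estimate gives the second. Symmetry follows from $G(x,y)=G(y,x)$. By construction $\cF$ commutes with the reflection and with the translations of $\theta$. Differentiating the latter property gives \eqref{eq:ward}.

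Take $v=v_0$ and split the integral at $\kappa=\De^{2/3}$. For $|\eta|\le\kappa$ use \eqref{eq:G} with $\ep=E$. For $|\eta|\ge\kappa$ one has $\|G\|\le2/|\eta|$ and $\|G_0\delta_0\|^2\le C/|\eta|$, so that
\[
G(0,0)=(G_0-G_0V^\theta G_0)(0,0)+O(\De^2/\eta^2).
\]
The free chain has density $\rho$ at $\mu_0$, and $\re G_0(0,0)=O(\eta)$. Therefore
\[
\varrho(v_0)=\rho-\Big(\chi_\kappa(\al)+\frac1{2\pi a}\int_0^\kappa\frac{d\eta}E\Big)v_0+O\Big(\kappa^2+\frac{\De^2}\kappa\Big),
\]
and \eqref{eq:gap} yields the bound on $\cF(v_0)$.
\end{proof}

\begin{rmk}\label{rmk:HF}
Let $(V,W)$ be a bounded stationary process and let $F$ be analytic near the spectrum of $H_V$. By Cauchy's formula and stationarity, the derivative of $\langle F(H_{V+tW})(0,0)\rangle$ at $t=0$ is $\langle F'(H_V)(0,0)W_0\rangle$. In particular, if $v$ is admissible and $\mu$ is in the gap, the differential of $v\mapsto e_\mu(\PP_v)$ on $C(\T)$ is $w\mapsto(\cF(v),w)$.
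\end{rmk}

\section{The modified energy: a global lower bound}\label{sec:4}

In this section we prove the following result.

\begin{prop}\label{prop:main}
Let $v$ be admissible and let $U\in C^2(\R)$ satisfy $|U''|\le g$ and $U'\circ v=\cF(v)$. Then there is $\mu$, with $|\mu-\mu_0|\le\De^{7/6}$, such that every state satisfies
\[
e^U_\mu(\PP)\ge e^U_\mu(\PP_v)+c\,d_v(\PP).
\]
\end{prop}

We fix an admissible $v$, write $d=d_v(\PP)$, and denote by $\|\cdot\|$ the $L^2$ norm of a random variable.

\begin{defi}
A \emph{phase} for $\PP$ is a jointly stationary process $(V_x,\theta_x)$, with $V$ of law $\PP$ and $\theta_x\in\T$, such that $\theta_{x+1}=\theta_x+\al+\xi_x$ with $|\xi_x|\le g$. We set
\[
W_x=V_x-v(\theta_x),\qquad\cD=\|W_0\|^2+\|\xi_0\|^2 .
\]
\end{defi}

\begin{lemma}\label{lem:phase}
Every state has a phase with $\cD\le Cd$.
\end{lemma}

\begin{proof}
For $|\omega|\le\pi$ one has
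\begin{equation}\label{eq:sep}
\frac1L\sum_{x=0}^{L-1}(V^{\vt+\omega}_x-V^\vt_x)^2\ge c\De^2\omega^2 .
\end{equation}
Indeed this is explicit for $v_0$, and $v-v_0$ has Lipschitz constant at most $\De^{6/5}$. Apply a measurable choice of minimiser in \eqref{eq:d} to the sequence $(V_{y+x})_x$; call $\vt_y$ the minimiser and $d_y$ the minimum. Let $\omega_y\in(-\pi,\pi]$ represent $\vt_{y+L}-\vt_y-L\al$. The two windows overlap on $L$ sites, so $\De^2\omega_y^2\le C(d_y+d_{y+L})$.

Choose a residue class modulo $L$ uniformly and independently of $V$. For $y$ in this class and $0\le x<L$, set $\theta_{y+x}=\vt_y+x(\al+\omega_y/L)$. Then $\xi_{y+x}=\omega_y/L$ and $|W_{y+x}|\le|V_{y+x}-V_x^{\vt_y}|+C\De|\omega_y|$. Averaging gives the bound.
\end{proof}

Let $\eta_1\le\eta_0$ be a small constant, to be fixed at the end of the section. Constants $C_1,c_1$ may depend on $\eta_1$, while $C,c$ do not, and $g$ is small in terms of $\eta_1$. Let $|\mu-\mu_0|\le\De^{7/6}$. From $\pi|t|=\int_0^\infty\log(1+t^2/\eta^2)d\eta$ we obtain
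\begin{equation}\label{eq:split}
\big\langle\min\{H_V-\mu,0\}(0,0)\big\rangle=\langle h(V)\rangle-\frac1\pi\int_0^{\eta_1}(\gamma-\log\eta)\,d\eta .
\end{equation}
Here $\gamma=\langle\log|H_V-z|(0,0)\rangle$ and $h(V)=F(H_V)(0,0)$, where $F$ is a primitive of
\[
F'(t)=\frac12-\frac1\pi\arctan\frac{t-\mu}{\eta_1}.
\]
We treat the two terms in turn. For $0<\eta\le\eta_1$ we use Lemma \ref{lem:frame} with $\mathfrak X=C^2(\T)$, so that $E\le\ep\le E+2\De^{7/6}/E$. Set
\begin{equation}\label{eq:J}
\ms J(\theta)=(\ms F^{-1}\ms F')(\theta+\al),\qquad j=\re\tr(\ms P_+\ms J).
\end{equation}
Since $\ms C^{-1}\ms C'=i\sigma_3/2$, one has $\ms J=i\sigma_3/2+O(\ep)$ and $j=O(\ep)$ in $C^1(\T)$.

\begin{lemma}\label{lem:low}
Let $0<\eta\le\eta_1$ and set $k=a^{-1}\re\tr(\ms P_+\ms B^{-1}\ms N\ms B)$. For every state and every phase one has
\[
\gamma\le\big\langle\log|\La_+(\theta_0)|-j(\theta_0)\xi_0+k(\theta_0)W_0\big\rangle
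+\frac{\|W_0\|^2}{4aE}+\frac{C\ep}E\cD-\mathbf 1_{\eta\le\De}\,\frac{cd-g\cD}\De .
\]
Equality holds if $\cD=0$.
\end{lemma}

\begin{proof}
\textbf{1.} Let $\psi$ solve $H_V\psi=z\psi$ and decay at $-\infty$. Thouless' formula \cite{T} states that $\gamma=\langle\log|\psi_1/\psi_0|\rangle$. Set $\varphi_x=\ms F(\theta_x)^{-1}\Psi_x$. The process $\log(|\varphi_x|/|\psi_x|)$ is stationary and bounded, so $\gamma=\langle\log(|\varphi_1|/|\varphi_0|)\rangle$. Define the stationary unit vector $\bn_x\in\R^3$ by $\varphi_x\varphi_x^\dagger=|\varphi_x|^2(1+\bn_x\cdot\bs)/2$, and set
\[
\bnu_x=\bn_x-\bn^*,\qquad r_x=|W_x|+|\xi_x|+E|\bnu_x| .
\]
If $\cD=0$ then $\bnu_x=0$ and $d=0$, which gives the last assertion. We omit the index $x=0$ when no confusion can arise. By \eqref{eq:conj}, $\ms N^2=0$ and Lemma \ref{lem:frame},
\begin{equation}\label{eq:step}
\varphi_1=\pm\big(1-\xi\ms J+O(\xi^2)\big)\,\ms D\,\Big(1+\frac Wa\ms B^{-1}\ms N\ms B\Big)\varphi_0 .
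\end{equation}
Normalise $|\varphi_0|=1$. Since $|\ms P_-\varphi_0|^2=|\bnu|^2/4$, one has
\[
\log|\ms D\varphi_0|=\log|\La_+|-\frac E{2a}|\bnu|^2+O(\ep E|\bnu|^2).
\]
Expand $\log|\varphi_1|$ to first order in $W$ and $\xi$. As functions of $\bn$, the two coefficients are $\be\cdot\bn/a+O(\ep)$ and $O(\ep)$ in $C^1(S^2)$. At $\bn=\bn^*$ they equal $k$ and $-j$. Hence, using $\ep\ge E$,
\begin{equation}\label{eq:growth}
\log|\varphi_1|=\log|\La_+|-j\xi+kW+\frac1a\Big(W\be\cdot\bnu-\frac E2|\bnu|^2\Big)+O\Big(\frac\ep Er^2\Big).
\end{equation}
No smallness of $\bnu$ is assumed here.

Let $\pi_{\bn}$ be the projection onto the plane orthogonal to $\bn$, and let $\be_3=(0,0,1)$. To first order, the matrix $1+\boldsymbol y\cdot\bs-it\sigma_3/2$, with $\boldsymbol y$ and $t$ real, moves $\bn$ by $2\pi_{\bn}\boldsymbol y+t\,\be_3\times\bn$. The matrix $\ms D$ fixes $\bn^*$ exactly, so the error it contributes is $O(\ep E|\bnu|)$. Since $|W|+|\xi|\le3g$, \eqref{eq:step} gives
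\begin{equation}\label{eq:spin}
\bn_1-\bn_0=\frac2a\pi_{\bn}(E\bn^*+W\be)+\Big(\frac{2W}a+\xi\Big)\be_3\times\bn+O\big((\ep+g)r\big).
\end{equation}
In particular $|\bn_1-\bn_0|\le Cr$.

\textbf{2.} For $\boldsymbol y=(y^{(1)},y^{(2)},y^{(3)})$ write $\hat y=y^{(2)}+iy^{(1)}$, so that $\be\cdot\boldsymbol y=\re({\rm e}^{i\theta}\hat y)$. The stationary process $Y_x={\rm e}^{2i\theta_x}\hat\nu_x^2$ satisfies $|Y_1-{\rm e}^{2i\al}Y_0|\le Cr_0(|\bnu_0|+|\bnu_1|)$. So $|\langle Y\rangle|\le C\|r\|\|\bnu\|\le C\|r\|^2/E$, that is
\begin{equation}\label{eq:avg}
2\|\be\cdot\bnu\|^2=\|\hat\nu\|^2+O(\|r\|^2/E).
\end{equation}
Define
\[
X=W-2E\,\be\cdot\bnu,\qquad S=\|X\|^2+2E^2\|\nu^{(3)}\|^2 .
\]
By \eqref{eq:avg} we can complete the square:
\[
\Big\langle W\be\cdot\bnu-\frac E2|\bnu|^2\Big\rangle=\frac{\|W\|^2-S}{4E}+O(\|r\|^2).
\]
Again by \eqref{eq:avg}, $2E^2\|\hat\nu\|^2=\|W-X\|^2+O(E\|r\|^2)$. For $\eta_1$ small this implies
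\begin{equation}\label{eq:rS}
\|r\|^2\le C(S+\cD).
\end{equation}
Taking the expectation of \eqref{eq:growth}, and using that $\ep\le2\eta_1$ is small, we find
\[
\gamma\le\langle\log|\La_+|-j\xi+kW\rangle+\frac{\|W\|^2}{4aE}+\frac{C\ep}E\cD-\frac S{8aE}.
\]
It remains to prove that
\begin{equation}\label{eq:dS}
d\le CS+Cg^2\cD\qquad\text{for }\eta\le\De .
\end{equation}

\textbf{3.} Let $\eta\le\De$. Then $\De\le E\le\sqrt2\De$ and $\ep\le g$. Set $Z_x=E\hat n_x{\rm e}^{i(\theta_x-x\al)}$. As $2E\be\cdot\bn^*=v_0$, one has
\begin{equation}\label{eq:VZ}
V_x=2\re(Z_x{\rm e}^{ix\al})+X_x+(v-v_0)(\theta_x).
\end{equation}
We show that $Z_x$ is almost constant on a window. Insert $W=X+2E\be\cdot\bnu$ into \eqref{eq:spin}. At fixed $\bn$, the mean over $\theta$ of $\bn^*+2(\be\cdot\bnu)\be$ is $\bn-\nu^{(3)}\be_3$, and $\pi_{\bn}\bn=0$. The mean of $\be\cdot\bnu$ is zero. The term $\xi\be_3\times\bn$ changes $\hat n$ by $-i\xi\hat n$, and this cancels to first order against the increment of $\theta_x-x\al$. Therefore
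\[
Z_{x+1}-Z_x=E^2\sum_{l=\pm1,\pm2}{\rm e}^{ilx\al}\,b_{l,x}+E\,O\big(|X_x|+E|\nu_x^{(3)}|+gr_x\big).
\]
Here $b_{l,x}={\rm e}^{i(l+1)(\theta_x-x\al)}P_l(\bn_x)$, where the $P_l$ are polynomials with bounded coefficients which vanish at $\bn^*$. So $|b_{l,x}|\le C|\bnu_x|$ and $|b_{l,x+1}-b_{l,x}|\le Cr_x$. Summing by parts and using $EL\le2$, we obtain
\[
\|Z_x-Z_0\|\le C(\sqrt S+g\|r\|),\qquad0\le x<2L .
\]
Write $\hat n_0=|\hat n_0|{\rm e}^{i\omega}$ with $|\omega|\le\pi$, and put $\vt=\theta_0+\omega$. Since $\hat n^*=\De/E\ge1/\sqrt2$ and $|\bn_0|=|\bn^*|=1$, one has $|\omega|\le C|\bnu_0|$ and $|Z_0-\De{\rm e}^{i\vt}|\le CE|\nu_0^{(3)}|$. Also
\[
\|(v-v_0)(\theta_x)-(v-v_0)(\vt+x\al)\|\le C\De^{6/5}(\|\bnu\|+L\|\xi\|)\le g\|r\| .
\]
Now \eqref{eq:VZ} gives $\|V_x-V_x^\vt\|\le C(\sqrt S+g\|r\|)$ for $0\le x<2L$. Together with \eqref{eq:rS} this proves \eqref{eq:dS}.
\end{proof}

\begin{lemma}\label{lem:high}
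There are functions $h_1,h_2\in C^1(\T)$, continuous in $\mu$, with $\|h_1\|_{C^1}\le C_1\De$ and $|\bar h_1|\le C_1\De^2$, such that for every state and every phase
\[
\langle h(V)\rangle\ge\big\langle h(V^{\theta_0})+h_1(\theta_0)\xi_0+h_2(\theta_0)W_0\big\rangle-\tfrac12\max_q\chi_{\eta_1}(q)\,\|W_0\|^2-C_1g\cD .
\]
\end{lemma}

\begin{proof}
The function $F$ is holomorphic for $|\im t|<\eta_1$. Set $\tilde h(V)=F'(H_V)(0,0)$ and $\partial_x=\partial/\partial V_x$. By Cauchy's formula and the Combes--Thomas bound, the derivatives $\partial_{x_1}\cdots\partial_{x_m}$ of $h$, $\tilde h$ and $\partial_\mu\tilde h$ are bounded by $C_1{\rm e}^{-c_1\sum|x_i|}$, for $m\le2$ and $\sup|V_x|\le1$.

Put $\tilde V_x=v(\theta_x)$. By Remark \ref{rmk:HF} and Taylor's formula,
\[
\langle h(V)\rangle=\langle h(\tilde V)\rangle+\langle\tilde h(\tilde V)W_0\rangle-\frac12\sum_x\chi^x\langle W_0W_x\rangle+O(C_1g\cD),
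\]
where $\chi^x=-\partial_x\tilde h$ is computed at $V=0$, $\mu=\mu_0$. The Fourier transform of $\chi^x$ is $\chi_{\eta_1}$, so the sum is at most $\max\chi_{\eta_1}\|W_0\|^2$.

Write $\theta_x=\theta_0+x\al+\Xi_x$, where $\Xi_x$ is, up to a sign, a sum of $|x|$ consecutive $\xi_y$. Then $\|\Xi_x\|\le|x|\|\xi_0\|$. With $h_2(\theta)=\tilde h(V^\theta)$ and $h^x(\theta)=\partial_xh(V^\theta)\,v'(\theta+x\al)$, the first two terms equal
\[
\langle h(V^{\theta_0})\rangle+\sum_x\langle h^x(\theta_0)\Xi_x\rangle+\langle h_2(\theta_0)W_0\rangle+O(C_1\De\cD).
\]
One has $\|h^x\|_{C^1}\le C_1\De{\rm e}^{-c_1|x|}$. The mean of $h^x$ is at most $C_1\De^2{\rm e}^{-c_1|x|}$ in modulus, since $v'$ has zero mean and $V^\theta=O(\De)$. By stationarity,
\[
\langle h^x(\theta_0)\xi_y\rangle=\langle h^x(\theta_{-y})\xi_0\rangle=\langle h^x(\theta_0-y\al)\xi_0\rangle+O(\|h^x\|_{C^1}|y|\cD).
\]
Summing over $x$ and over the $\xi_y$ which occur in $\Xi_x$ defines $h_1$.
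\end{proof}

The total coefficient of $\xi_0$ in \eqref{eq:split} is $f_1=h_1+\pi^{-1}\int_0^{\eta_1}j\,d\eta$. It satisfies $\|f_1'\|_\infty\le C\eta_1$. The next lemma, proved in Appendix \ref{app:b}, fixes the chemical potential.

\begin{lemma}\label{lem:mu}
There is $\mu$, with $|\mu-\mu_0|\le\De^{7/6}$, such that $\bar f_1=0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $\mu$ from Lemma \ref{lem:mu}. Expand $V_0^2/2g-\rho V_0-U(V_0)$ around $v(\theta_0)$, and insert Lemmas \ref{lem:low} and \ref{lem:high} into \eqref{eq:split}. The explicit terms in $\|W_0\|^2$ have the coefficient
\[
\frac12\Big(\frac1g-\max\chi_{\eta_1}-\frac1{2\pi a}\int_0^{\eta_1}\frac{d\eta}E\Big)\ge-C\eta_1^{1/4},
\]
by Lemma \ref{lem:chi} and \eqref{eq:gap}. Moreover $\int_0^{\eta_1}(\ep/E)d\eta\le\eta_1+C\De^{1/6}$. So there are $f_0\in C^1(\T)$ and $f_2\in C(\T)$ such that, for every state and every phase,
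\begin{equation}\label{eq:pre}
e^U_\mu(\PP)\ge\big\langle f_0(\theta_0)+f_1(\theta_0)\xi_0+f_2(\theta_0)W_0\big\rangle+cd-C\eta_1^{1/4}\cD .
\end{equation}
Equality holds when $\cD=0$, and hence $e^U_\mu(\PP_v)=\bar f_0$.

Next we identify the linear terms. Let $y,w$ be smooth real functions, and let $\vt_x=\vt+x\al$ with $\vt$ uniform. For small $t$ apply \eqref{eq:pre} to
\[
\theta_x=\vt_x+t\,y(\vt_x),\qquad V_x=v(\theta_x)+t\,w(\vt_x).
\]
The left-hand side is $\bar f_0+o(t)$, by Remark \ref{rmk:HF} and $U'\circ v=\cF(v)$. The right-hand side is
\[
\bar f_0+t\big[(f_0',y)+(f_1,Ty-y)+(f_2,w)\big]+o(t).
\]
As $t$ can have either sign, $f_2=0$ and $f_0'=f_1-T^{-1}f_1$. Since $\bar f_1=0$, the function $f_1$ has a periodic primitive $f_3$, and $f_0=\bar f_0+f_3-T^{-1}f_3$. By stationarity $\langle f_3(\theta_0-\al)\rangle=\langle f_3(\theta_0+\xi_0)\rangle$. Thus
\[
\langle f_0(\theta_0)+f_1(\theta_0)\xi_0\rangle=\bar f_0-\big\langle f_3(\theta_0+\xi_0)-f_3(\theta_0)-f_3'(\theta_0)\xi_0\big\rangle\ge\bar f_0-C\eta_1\cD .
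\]
With the phase of Lemma \ref{lem:phase}, \eqref{eq:pre} becomes $e^U_\mu(\PP)\ge e_\mu^U(\PP_v)+(c-C\eta_1^{1/4})d$. We conclude by fixing $\eta_1$ small enough.
\end{proof}

\section{The range equation: small divisors}\label{sec:5}

From now on $\|\cdot\|$ is the norm of $L^2(\T,d\theta/2\pi)$, and $\Pi$ is the orthogonal projection onto the invariant functions. For $g^2/2\le s\le g^2$, let $\cU_s$ be the set of even $v\in\cH_s$, real on $\T$, such that
\[
\|v-v_0\|_s+\|v'-v_0'\|_s\le\De^{5/4}.
\]

\begin{prop}\label{prop:kam}
Assume Hypothesis \ref{hyp1}. Then \eqref{eq:range} has a real solution with $v\in\cU_{g^2/2}$ and $\|\la\|_{g^2/2}\le\De^{5/4}$.
\end{prop}

An odd function $y\in\cH_s$ vanishes at $0$ and $\pi$. By the maximum principle $\|y/\sin\theta\|_s\le Cg^{-2}\|y\|_s$. Hence for $v\in\cU_s$ one has $v'=-2\De(1+O(g))\sin\theta$, and
\begin{equation}\label{eq:div}
\|y/v'\|_s\le Cg^{-2}\De^{-1}\|y\|_s\qquad\text{for odd }y .
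\end{equation}

\begin{lemma}\label{lem:U}
Let $v\in\cU_s$ and $b=\cF(v)'/v'$. Then $\|b\|_s\le\De^{1/5}$, and the assumptions of Proposition \ref{prop:main} hold with a function $U$ such that $U''\circ v=b$.
\end{lemma}

\begin{proof}
By Cauchy's estimate $v$ is admissible. By \eqref{eq:ward}, $\cF(v)'=\cF(v_0)'+\cL(v)v'-\cL(v_0)v_0'$. So $\|\cF(v)'\|_s\le Cg^{-1}\De^{5/4}$ by Lemma \ref{lem:F}, and \eqref{eq:div} bounds $b$. The function $v$ is strictly decreasing on $[0,\pi]$. Define $U''(v(\theta))=b(\theta)$ there, extend $U''$ continuously by constants, and set $U'(v(0))=\cF(v)(0)$. Then $U'\circ v=\cF(v)$ on $[0,\pi]$, and on $\T$ by parity.
\end{proof}

Fix $v\in\cU_s$ and set
\[
u=v'/\De,\qquad\tL=\cL(v)-b,\qquad\nabla=(1-T)/\De .
\]
The identity \eqref{eq:ward} says that $\tL u=0$. In the language of \cite{CG2}, $b$ plays the role of the self-energy at zero momentum, and the counterterm removes it.

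Write $1-T^x=S_x\nabla$, where $S_x$ is a Laurent polynomial in $T$ whose coefficients have $\ell^1$ norm $\De|x|$. Put $u_x=T^xu$, and identify functions with multiplication operators. Since $\tL u=0$ and $\tL$ is symmetric, one has for all $h$
\[
\tL(uh)=A_1\nabla h,\qquad u\tL(uh)=\nabla^tA_2\nabla h,
\]
where $A_1=-\sum_xK_xu_xS_x$ and $A_2=-\sum_{x>0}S_x^t\,uK_xu_x\,S_x$. Define the symmetric operator
\[
\cM=\tL+A_1u+uA_1^t+uA_2u .
\]
By \eqref{eq:Lb}, the norms of its coefficients have sum at most $C/g$. Suppose that
\begin{equation}\label{eq:fh}
w=f+uh,\qquad\nabla h=uf .
\end{equation}
Then, with $k=A_1^tf+A_2(uf)$, the identities above give
\begin{equation}\label{eq:M}
\cM f=\tL w+uk,\qquad\nabla^tk=u\tL w,\qquad(w,\tL w)=(f,\cM f).
\end{equation}
We shall also use the bound
\begin{equation}\label{eq:inv}
\|(\nabla+u^2)^{-1}\|\le C\qquad\text{on }L^2(\T).
\end{equation}
To prove it, write $\De(\nabla+u^2)=1+\De u^2-T$ and expand the inverse in powers of $(1+\De u^2)^{-1}T$. The $m$-th power has norm at most $C(1-c\De)^m$, because $u^2+u_1^2\ge c$ on $\T$.

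Set $|w|_s=\sup_{|t|<s}\|w(\cdot+it)\|$. By Hypothesis \ref{hyp1}, which we assume in the rest of the section, $\nabla$ has an inverse on the analytic functions in $\ker\Pi$, and
\begin{equation}\label{eq:small}
|\nabla^{-1}y|_{s-\delta}\le C\delta^{-\tau}|y|_s,\qquad\text{and}\qquad|\nabla^{-1}y|_s\le CQ|y|_s\quad\text{if }\rho=P/Q .
\end{equation}
The same holds for $\nabla^t$.

\begin{lemma}\label{lem:coer}
One has $(f,\cM f)\ge c\|f\|^2$ for all real $f\in L^2(\T)$ with $\Pi(uf)=0$.
\end{lemma}

\begin{proof}
The orthogonal projection onto the space $\Pi(uf)=0$ is
\[
\cQ f=f-u\,\Pi(uf)/\Pi(u^2),\qquad\Pi(u^2)=2+O(\De^{1/4}).
\]
It preserves analyticity, so we may assume that $f$ is analytic. Define $h=\nabla^{-1}(uf)$ and $w$ by \eqref{eq:fh}. By Remark \ref{rmk:HF} and Lemma \ref{lem:U},
\[
e^U_\mu(\PP_{v+tw})-e^U_\mu(\PP_v)=\tfrac12t^2(w,\tL w)+o(t^2).
\]
For the configuration $(v+tw)(\theta+x\al)$, the minimiser in \eqref{eq:d} is $\theta+O(t)$ by \eqref{eq:sep}. Hence $d_v(\PP_{v+tw})=t^2d_2+o(t^2)$, where
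\[
d_2=\frac1{2L}\sum_{x=0}^{2L-1}\|T^xw-m\,u_x\|^2
\]
and, for each $\theta$, the number $m(\theta)$ minimises the corresponding sum of squares. Proposition \ref{prop:main} and \eqref{eq:M} give $(f,\cM f)\ge cd_2$.

Set $\tilde h=L^{-1}\sum_{x=0}^{L-1}T^{-x}m$. By convexity $\|w-u\tilde h\|^2\le2d_2$. The windows at $\theta$ and $\theta+L\al$ overlap on $L$ sites, on which the average of $u_x^2$ is at least $1$. So $\|m-T^Lm\|^2\le Cd_2$, and therefore $\|\nabla\tilde h\|^2\le Cd_2$. By \eqref{eq:fh},
\[
(\nabla+u^2)(h-\tilde h)=u(w-u\tilde h)-\nabla\tilde h,\qquad f=(w-u\tilde h)-u(h-\tilde h).
\]
Then \eqref{eq:inv} gives $\|f\|^2\le Cd_2$.
\end{proof}

\begin{lemma}\label{lem:lin}
There is a real linear operator $\cG$, defined on the even functions $y$ with $|y|_s<\infty$ and $\Pi(uy)=0$, such that $\cG y$ is even and $\tL\cG y=y$. One has $|\cG y|_{s-\delta}\le C\delta^{-2\tau}|y|_s$ for $0<\delta<s$. If $\rho=P/Q$ one also has $|\cG y|_s\le CQ^2|y|_s$.
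\end{lemma}

\begin{proof}
Set $\hM=\cQ\cM\cQ+1-\cQ$. By Lemma \ref{lem:coer}, $\hM\ge c$ on $L^2(\T)$. For $|\im\omega|<s$, let $\hM^\omega$ be the operator on $L^2(\T)$ whose coefficients are evaluated at $\theta+\omega$. For $v=v_0$ the bound $C/g$ on the coefficients holds in the strip $|\im\theta|<1/2$. By Cauchy's estimate, \eqref{eq:Lb} and Lemma \ref{lem:U},
\[
\|\hM^{it}(v)-\hM^0(v_0)\|\le Cg^{-1}(|t|+\De^{1/5})\le Cg,\qquad|t|<s .
\]
Real translations act unitarily, so $\|(\hM^\omega)^{-1}\|\le C$ in the whole strip. If $\hM f=y'$, the holomorphic function $\omega\mapsto(\hM^\omega)^{-1}y'(\cdot+\omega)$ equals $f(\cdot+\omega)$ for real $\omega$. Hence $|f|_{s'}\le C|y'|_{s'}$ for all $s'\le s$.

Given $y$, define
\[
k_0=(\nabla^t)^{-1}(uy),\qquad f=\hM^{-1}\cQ(y+uk_0),\qquad w=f+u\nabla^{-1}(uf).
\]
Then $\cQ f=f$, so $w$ is well defined, and $\cM f=y+u(k_0+k_1)$ with $k_1$ invariant. By \eqref{eq:M}, the function $k_2=k-k_0-k_1$ satisfies $\tL w-y=-uk_2$ and $\nabla^tk_2=u(\tL w-y)$. Thus $(\nabla^t+u^2)k_2=0$, and $k_2=0$ by \eqref{eq:inv}. So $\tL w=y$. Since $\tL$ commutes with the reflection, we can take for $\cG y$ the even part of $w$. The bounds follow from \eqref{eq:small}.
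\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kam}]
Set $s_n=g^2(1+2^{-n})/2$ and $\delta_n=s_n-s_{n+1}$. Starting from $v_0$ and $\la_0=0$, we construct $v_n\in\cU_{s_n}$ and odd invariant functions $\la_n$. For irrational $\rho$ all $\la_n$ vanish. For $\rho=P/Q$ we require
\begin{equation}\label{eq:lam}
Q^2(\|\la_n\|_{s_n}+\|\la_n'\|_{s_n})\le\De^{5/4}.
\end{equation}
Write $\cF(v_n)=\la_n\sin\theta+R_n$ and $r_n=\|R_n\|_{s_n}/\De$. By Lemma \ref{lem:F}, $r_0\le C\De^{1/3}$.

Take $v=v_n$ in the constructions above. Then
\[
\cL(v_n)=\tL+b_n+R_n'/v_n',\qquad b_n=(\la_n\sin\theta)'/v_n' .
\]
For even $y$ set $\ell(y)=-\Pi(uy)/\Pi(u\sin\theta)$ and $\cP y=y+\ell(y)\sin\theta$. The denominator is $-1+O(\De^{1/4})$. The function $\ell(y)$ is odd and invariant, and $\Pi(u\cP y)=0$. The operator $b_n\cG\cP$ has norm at most $1/2$ with respect to $|\cdot|_{s_n}$. Indeed it vanishes for irrational $\rho$, and otherwise we use \eqref{eq:div}, \eqref{eq:lam} and Lemma \ref{lem:lin}. Define
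\[
y=-(1+b_n\cG\cP)^{-1}R_n,\qquad w=\cG\cP y,\qquad v_{n+1}=v_n+w,\qquad\la_{n+1}=\la_n+\ell(y).
\]
Then $(\tL+b_n)w+R_n=\ell(y)\sin\theta$, so that
\[
R_{n+1}=(R_n'/v_n')\,w+\big[\cF(v_n+w)-\cF(v_n)-\cL(v_n)w\big].
\]
In the strip of width $s_{n+1}$, the functions $w$ and $w'$ are bounded by $C\delta_n^{-2\tau-2}\De r_n$. In the rational case the same bound holds for $Q^2\ell(y)$ and $Q^2\ell(y)'$, because $\ell(y)$ has only harmonics of order at least $Q$. By \eqref{eq:Lb} and \eqref{eq:div},
\[
r_{n+1}\le C\delta_n^{-A}r_n^2,\qquad A=4\tau+5 .
\]
Since $g^{-2A}r_0$ is small, induction gives $r_n\le2^{-An}r_0$. The increments then have sum at most $Cg^{-4\tau-4}\De^{4/3}$, which is less than $\De^{5/4}$. So $v_{n+1}\in\cU_{s_{n+1}}$ and \eqref{eq:lam} persists. The limit solves \eqref{eq:range}.
\end{proof}

\section{The bifurcation equation: fixing the phase}\label{sec:6}

Let $v,\la$ be given by Proposition \ref{prop:kam}, $U$ by Lemma \ref{lem:U} and $\mu$ by Proposition \ref{prop:main}. The function $U\circ v$ is analytic, with derivative $\De\la u\sin\theta$. Define the \emph{pinning energy}
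\[
\Phi=\Pi(U\circ v),
\]
and let $\Theta$ be the set where $\Phi$ is minimal. For irrational $\rho$ the function $\Phi$ is constant. In any case it is analytic, so $\Theta$ is finite or equal to $\T$. Since $\la$ is invariant,
\begin{equation}\label{eq:Phi}
\Phi'=\De\,\la\,\Pi(u\sin\theta)=-\De\la\,(1+O(\De^{1/4})).
\end{equation}
Thus every $\vt\in\Theta$ solves the bifurcation equation \eqref{eq:bif}. We now remove the counterterm.

\begin{lemma}\label{lem:rem}
Every state satisfies $\langle U(V_0)\rangle\ge\min\Phi-Cg\,d_v(\PP)$.
\end{lemma}

\begin{proof}
Write $U\circ v=\Phi+\Gamma-T\Gamma$ with $\Pi\Gamma=0$. Then $\Gamma'=\la\,\nabla^{-1}(1-\Pi)(u\sin\theta)$. By \eqref{eq:small}, on $\T$ one has $|\Gamma'|\le Cg^{-2\tau-2}|\la|$ and $|\Gamma''|\le g$.

The function $\Phi_*=\Phi-\min\Phi$ is non-negative, so $(\Phi')^2\le2\|\Phi''\|_\infty\Phi_*$. By \eqref{eq:Phi} and Cauchy's estimate, $\|\Phi''\|_\infty\le Cg^{-2}\De^{9/4}$. Hence $\la^2\le Cg^{-2}\De^{1/4}\Phi_*$, and so
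\[
|\la(\theta)|+|\Gamma'(\theta+\al)|\le\sqrt{g\,\Phi_*(\theta)} .
\]
Take the phase of Lemma \ref{lem:phase}. Expand $U$ around $v(\theta_0)$, where $U'=\la(\theta_0)\sin\theta_0$, and use $\langle\Gamma(\theta_0)\rangle=\langle\Gamma(\theta_0+\al+\xi_0)\rangle$. This gives
\[
\langle U(V_0)\rangle\ge\min\Phi+\Big\langle\Phi_*(\theta_0)-\sqrt{g\,\Phi_*(\theta_0)}\,(|W_0|+|\xi_0|)\Big\rangle-g\cD\ge\min\Phi-2g\cD .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Statement (ii) is contained in Lemma \ref{lem:green}. It implies that $e=e_\mu$ on every mixture of the states $\PP_{v,\vt}$. Set $e_*=e^U_\mu(\PP_v)$. By Proposition \ref{prop:main} and Lemma \ref{lem:rem}, every state satisfies
\begin{equation}\label{eq:final}
e(\PP)\ge e_\mu(\PP)=e^U_\mu(\PP)+\langle U(V_0)\rangle\ge e_*+\min\Phi+c\,d_v(\PP).
\end{equation}
The continuous function $\vt\mapsto e^U_\mu(\PP_{v,\vt})$ has mean $e_*$, and it is at least $e_*$ by Proposition \ref{prop:main}. So it is constant, and
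\begin{equation}\label{eq:eP}
e(\PP_{v,\vt})=e_*+\Phi(\vt).
\end{equation}
Hence $\min e=e_*+\min\Phi$, and \eqref{eq:final} is statement (iii).

A ground state has $d_v=0$. Almost surely, then, $V$ agrees on every window with some $V^\vt$. By \eqref{eq:sep} the value of $\vt$ is unique, and it is the same for overlapping windows. So $V=V^\vt$, with a random $\vt$ whose law is invariant under the rotation by $\al$. The state is therefore a mixture of the $\PP_{v,\vt}$. By \eqref{eq:eP}, such a mixture is a ground state if and only if $\vt\in\Theta$ almost surely. Finally, \eqref{eq:sep} shows that $V^\vt$ has period $n$ only if $n\al\in2\pi\Z$. This proves (i), and Theorem \ref{thm:1} is its irrational case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Consider any configurations $V^{(N)}\in[-g,g]^N$ whose associated states converge to $\PP$. By comparing moments, the normalised eigenvalue distributions converge to the density of states of $\PP$. The sum of the $n_N$ lowest eigenvalues is $\max_{|\mu|\le3}[\mu n_N+\sum_j\min\{E_j-\mu,0\}]$. It follows that
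\[
N^{-1}\mathcal E_{N,n_N}(V^{(N)}-g\rho)\to e(\PP)-g\rho^2/2 .
\]
Apply this to a convergent subsequence of minimisers, and to the restrictions of $V^\vt$ with $\vt\in\Theta$. The limit state of the minimisers has energy at most $e(\PP_{v,\vt})=\min e$.
\end{proof}

\begin{rmk}
Nothing was required of the minima of $\Phi$, which may be degenerate. This matters because for large $Q$ the oscillation of $\Phi$ is exponentially small in $Q$, and we have no lower bound for it.
\end{rmk}

\begin{rmk}\label{rmk:all}
Proposition \ref{prop:main} and Lemma \ref{lem:U} do not use Hypothesis \ref{hyp1}. Apply them to $v_0$, with $U(0)=0$. Since $|U'\circ v_0|\le C\De^{4/3}$, Lemma \ref{lem:phase} gives $|\langle U(V_0)\rangle|\le C\De^{7/3}+Cg\,d_{v_0}(\PP)$. Comparing with $\PP_{v_0}$, we see that for \emph{every} $\rho\in I$ all ground states satisfy $d_{v_0}(\PP)\le C\De^{7/3}$. So on windows of length $2L$ they are close in mean square to a translate of $2\De\cos(2\pi\rho x)$, with relative error $O(\De^{1/6})$.
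\end{rmk}

\appendix

\section{Proof of Lemma \ref{lem:chi}}\label{app:a}

By parity we take $q\in[0,\pi]$, and we set $y=q-\al$. Put $t_k=-2\cos k$ and $F_\kappa(t)=1/2-\pi^{-1}\arctan((t-\mu_0)/\kappa)$. In Fourier variables
\[
\chi_\kappa(q)=\int_{-\pi}^{\pi}\frac{F_\kappa(t_k)-F_\kappa(t_{k+q})}{t_{k+q}-t_k}\,\frac{dk}{2\pi}.
\]
If $q\ne0,\al$, then $t_k$ and $t_{k+q}$ are never both equal to $\mu_0$. So the integrand is bounded uniformly in $\kappa$, and as $\kappa\to0$ we obtain the Lindhard function
\[
\chi_0(q)=\frac1{4\pi\sin(q/2)}\,{\rm p.v.}\!\int_{-p}^p\frac{dk}{\sin(k+q/2)}
=\frac1{4\pi\sin(q/2)}\log\left|\frac{\tan((q+\al)/4)}{\tan((q-\al)/4)}\right| .
\]
Uniformly in $q$ this is $(2\pi a)^{-1}\log(4\tan p/|y|)+O(|y|^{1/2})$.

For small $\eta$, write $\mu_0+i\eta=-2\cos k$ with $k=p+i\eta/a+O(\eta^2)$. Then $G_0(0,x)=i{\rm e}^{ik|x|}/(2\sin k)$. Hence $-\re G_0(0,x)^2$ equals $a^{-2}{\rm e}^{-2\eta|x|/a}\cos\al x$, up to an error which is $O(1)$ in $\ell^1(\Z)$. As $q+\al$ is bounded away from $2\pi\Z$, its Fourier transform is $2\eta\,a^{-1}(4\eta^2+a^2y^2)^{-1}+O(1)$. Integrating over $0<\eta<\kappa$,
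\[
\chi_0(q)-\chi_\kappa(q)=\frac1{4\pi a}\log\Big(1+\frac{4\kappa^2}{a^2y^2}\Big)+O(\kappa).
\]
Therefore
\[
\chi_\kappa(q)=\frac1{2\pi a}\log\frac{4a\tan p}{\sqrt{a^2y^2+4\kappa^2}}+O(\kappa+|y|^{1/2}),
\]
and by continuity this holds on all of $[0,\pi]$. It gives the first assertion, and also the second for $|y|\le\kappa^{1/2}$. For $|y|>\kappa^{1/2}$ the logarithm is smaller than at $y=0$ by at least $\frac12\log(1/\kappa)-C$, which exceeds the error term. \qed

\section{Proof of Lemma \ref{lem:mu}}\label{app:b}

Set $\kappa=\De^{2/3}$. By Lemma \ref{lem:frame} and \eqref{eq:J},
\[
\tr(\ms P_+\ms J)=\frac i4\tr\Big(\frac{\ms K\sigma_3}{E_\zeta}\Big)+O(\ep')=-\frac\zeta{2E_\zeta}+O(\ep')=\frac1{2i}\,\partial_\eta E_\zeta+O(\ep'),
\]
with $\ep'\le E+\De^{6/5}/E$. At $\eta=0$ the number $E_\zeta$ is real, and at $\eta=\kappa$ it equals $-i\zeta+O(\De^2/\kappa)$. Hence
\[
\int_0^\kappa\bar j\,d\eta=-\frac{\mu-\mu_0}2+O(g^{-1}\De^{6/5}).
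\]

For $\kappa\le\eta\le\eta_1$ we use the Weyl functions of $H_{V^\theta}$. Let $m_+(\theta)$ be the $(0,0)$ element of the resolvent of its restriction to $[0,\infty)$, and let $m_-(\theta)$ be the $(-1,-1)$ element for $(-\infty,-1]$. The matrix $\ms F$ maps an orthonormal eigenbasis of $\Sigma$ to vectors $d_-(1,m_-)$ and $d_+(m_+,1)$, where $|d_\pm|$ are positive periodic functions. Thus
\[
\re\tr(\ms P_+\ms F^{-1}\ms F')=(\log|d_-|)'-\re\frac{m_+m_-'}{1-m_+m_-}.
\]
For the free chain $m_\pm=m^0$, with $|m^0|\le1$ and $|1-(m^0)^2|\ge c$. The column of the free half-line resolvent at the end point has squared norm $\im m^0/\eta\le1/\eta$. Since $\eta$ is much larger than $\De$, the resolvent identity gives $|m_\pm-m^0|+|m_-'|\le C\De/\eta$. As $m_-'$ has zero mean, it follows that $|\bar j|\le C\De^2/\eta^2$. So this range contributes $O(\De^{4/3})$ to the integral.

Together with the bound on $\bar h_1$ in Lemma \ref{lem:high}, we obtain
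\[
\bar f_1=-\frac{\mu-\mu_0}{2\pi}+O(g^{-1}\De^{6/5}).
\]
This continuous function of $\mu$ has opposite signs at $\mu_0\pm\De^{7/6}$, so it vanishes in between. \qed

\end{document}
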